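\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\SL}{\mathsf L_0}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\sym}{\mathrm{sym}\,}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\osc}[1]{[\![#1]\!]}

\title{Wave attractors and the buckling load of imperfect axially compressed cylindrical shells}
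\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the scaling of the buckling load of an axially compressed cylindrical shell for an open set of shape imperfections, which contains arbitrarily small ones. The shell is a simply supported 3D elastic body of thickness $h$ under a uniform dead load. For an open and dense set of imperfections of negative Gaussian curvature, the constitutively linearized buckling stress is of exact order $h^{16/9}$. This is below the classical value $h$, below the empirical law $h^{3/2}$, and below the Korn constant. In nonlinear elasticity we prove that, at a load of this order, no deformation can be both stable and close to the linear response. The cause is the focusing of stress by asymptotic lines reflected at the ends of the shell. We also disprove the conjecture of Grabovsky and Harutyunyan that a buckling load which scales with the Korn constant is insensitive to imperfections.
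\end{abstract}

\section{Introduction}
According to the classical theory, a thin circular cylinder compressed along its axis loses stability at the stress
\begin{equation}\label{classical}
\sigma_{\rm cr}=\frac{Eh}{\sqrt{3(1-\nu_0^2)}},
\end{equation}
where $h$ is the thickness divided by the radius and $E,\nu_0$ are the elastic constants. Real cylinders fail much earlier, and the measurements are better fitted by $h^{3/2}$ than by $h$ \cite{zmc}. Since Koiter \cite{koiter} the discrepancy has been ascribed to imperfections of shape. Their effect is usually studied by expansions in the amplitude, or numerically, when the amplitude is at most comparable to the thickness; see \cite{ys} for a recent account. This leaves open which power of $h$ governs a shell with a fixed imperfection and no special symmetry.

Grabovsky and Harutyunyan \cite{gh} approached this question through 3D elasticity and the theory of buckling of slender bodies \cite{gt}. They justified (\ref{classical}) in \cite{gh15}, and showed in \cite{gh} that an imperfection of load can change the exponent to $5/4$. They also observed that, when the stress in the trivial branch is comparable to the load, the Korn constant bounds the buckling load from below. For the cylinder it is of order $h^{3/2}$ \cite{gh14}. They proposed that imperfections of shape bring the load down to this bound, and conjectured that a load which already scales with the Korn constant is insensitive to imperfections \cite[\S2.2]{gh}. Later, Harutyunyan and Rodrigues \cite{hr} placed the load between $h^{8/5}$ and $h^{3/2}$ for cylinders whose cross-section has points of zero curvature. For negatively curved shells held firmly at the boundary, the relevant power is $h^{4/3}$. It appears in formal buckling analysis \cite{ts}, in the Korn inequality \cite{har,yao}, and, under a further hypothesis, in its nonlinear counterpart \cite{cy}.

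In this paper we find the exponent for an open set of imperfections. We consider all imperfections that give the shell negative Gaussian curvature, for instance a slight waist. For an open and dense set of them the constitutively linearized buckling stress is of exact order
\[
h^{16/9},
\]
although the Korn constant is of order $h^{4/3}$. Thus arbitrarily small smooth imperfections take the load below $h^{3/2}$, and this persists under further perturbation of the shape. We also show that a buckling load proportional to the Korn constant can change its exponent under an arbitrarily small imperfection of load.

The mechanism is as follows. Forces in a negatively curved membrane travel along the asymptotic lines \cite{sp} and are reflected at the ends. Generically the reflected lines converge to closed orbits, and then no smooth membrane stress can carry the load. We show that an applied stress $\lambda$ produces a compression of order $\lambda h^{-2/3}$ in a band of width $d=h^{1/3}$. A negatively curved patch of size $d$ buckles at the stress $h^{4/3}d^{-2/3}=h^{10/9}$. Equating the two gives $\lambda=h^{16/9}$.

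The circle map defined by reflected characteristics goes back to John \cite{john}. Its attracting orbits are known in fluid mechanics as wave attractors \cite{ml}, and their mathematical theory is developed in \cite{cs,dwz,jw}. We take the geometric picture from these works. In particular, our estimate of the compliance is the elastic analogue of the viscosity-independent dissipation found by Ogilvie \cite{og}. Layers of width $h^{1/3}$ along asymptotic lines are familiar for shells under singular loads \cite{smb}. Here they are created by a uniform load.

Our lower bound concerns the constitutively linearized load, which is the quantity computed in \cite{gh,gh15,hr}. The upper bound is proved in nonlinear elasticity as well. We do not construct the nonlinear trivial branch. Clamped ends and compactly supported dents are not covered.

Section~\ref{s:setting} states the results. Section~\ref{s:surface} studies infinitesimal bendings of the middle surface and proves that our hypotheses are generic. Section~\ref{s:stress} describes the 3D stress in the trivial branch. Section~\ref{s:load} proves the scaling law and discusses imperfections of load.

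\section{Buckling of imperfect shells}\label{s:setting}
\subsection{The shell and its buckling load}
Let $\T=\R/2\pi\mathbb Z$ and $S=\T\times(0,L)$. The middle surface is
\[
x(\theta,z)=(1+\rho(\theta,z))e_r+ze_z,\qquad \rho\in C^\infty(\overline S),\quad\rho>-1,\quad\rho|_{\p S}=0 .
\]
Greek indices take the values $\theta,z$. We write $x_\alpha=\p_\alpha x$, $J_0=|x_\theta\times x_z|$, $\nu=x_\theta\times x_z/J_0$ and $b_{\alpha\beta}=\nu\cdot x_{\alpha\beta}$. The dual tangent basis is $x^\alpha$. Let $\CH$ be the set of imperfections $\rho$ with
\[
\det b<0,\qquad b_{\theta\theta}\ne0\qquad\text{on }\overline S .
\]
It is open in $C^\infty$. If $\p_z^2\rho>0$, then $\beta\rho\in\CH$ for all small $\beta>0$.

The shell is $\CC_h=\{X=x+t\nu:|t|<h/2\}$. We denote by $J$ the Jacobian of $X$, by $X_\alpha$ its derivatives, and by $X^\alpha,\nu$ the dual basis. The mean of $F$ over $t$ is $\bar F$, and $F^{(1)}=\overline{(t/h)F}$. \emph{All integrals over $\CC_h$ are divided by $h$}, and $\|\cdot\|$ is the $L^2$ norm on $\CC_h$ or $S$. The norm of $H^m(\T)$ is $\|\cdot\|_m$. The constants in $\ls$ and $\asymp$ may depend on $\rho$, $L$ and the material, but not on $h$, which is always small.

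The energy density $W$ is frame indifferent, $C^3$ near $SO(3)$, and satisfies $W_F(I)=0$. The tensor $\SL=W_{FF}(I)$ is isotropic and positive definite on symmetric matrices. As in \cite{gh}, the ends may move radially but not along the end circles. They carry a uniform axial dead load $\lambda\ell$:
\begin{gather*}
V_h=\Big\{\phi\in H^1(\CC_h;\R^3):\ \bar\phi\cdot e_\theta=0\text{ on }\p S,\ \int_{z=0}\bar\phi\cdot x_z\,d\theta=0\Big\},\\
\ell(\phi)=\int_{z=0}\bar\phi\cdot e_z\,d\theta-\int_{z=L}\bar\phi\cdot e_z\,d\theta .
\end{gather*}
The only rigid motions allowed by the first condition in $V_h$ are axial translations. The second condition removes them, and can be ignored in test functions.

The linearized trivial branch is $\lambda u^h$, where $u^h\in V_h$ and $\sigma_h=\SL e(u^h)$ satisfy
\begin{equation}\label{linel}
\int_{\CC_h}(\sigma_h,e(\phi))=\ell(\phi),\qquad\phi\in V_h,\qquad e(\phi)=\sym\nabla\phi .
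\end{equation}
Following \cite{gt,gh}, we set
\[
\mathfrak S_h(\phi)=\int_{\CC_h}(\SL e(\phi),e(\phi)),\qquad\mathfrak C_h(\phi)=\int_{\CC_h}(\sigma_h,\nabla\phi^T\nabla\phi),
\]
and define the constitutively linearized buckling load and the Korn constant by
\[
\hat\lambda(h)=\inf_{\phi\in V_h,\ \mathfrak C_h(\phi)<0}\frac{\mathfrak S_h(\phi)}{-\mathfrak C_h(\phi)},\qquad K(V_h)=\inf_{\phi\in V_h}\frac{\|e(\phi)\|^2}{\|\nabla\phi\|^2}.
\]

\subsection{Generic imperfections}
For $\rho\in\CH$ let $c_+>c_-$ be the roots of $b_{zz}+2b_{\theta z}c+b_{\theta\theta}c^2=0$. The asymptotic lines are the integral curves of
\[
D_\pm=\p_z+c_\pm\p_\theta,\qquad\text{with tangents }\tau_\pm=D_\pm x .
\]
Let $a_\pm(\theta,z)$ be the point where the $D_\pm$-line through $(\theta,z)$ meets $z=0$. Going up along $D_+$ and returning along $D_-$ defines the circle diffeomorphism
\[
T=a_-(\cdot,L)\circ a_+(\cdot,L)^{-1}.
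\]
It is \emph{Morse--Smale} if it has periodic points and $(T^q)'\ne1$ at each of them, $q$ being the period.

A membrane stress $\sum_\pm n_\pm\tau_\pm\otimes\tau_\pm$ is in equilibrium if
\begin{equation}\label{membrane}
\p_z\sum_\pm n_\pm\tau_\pm+\p_\theta\sum_\pm c_\pm n_\pm\tau_\pm=0 .
\end{equation}
Since $D_\pm\tau_\pm$ is tangent, this is a $2\times2$ hyperbolic system. A \emph{membrane state} is a smooth solution whose axial force $n_++n_-$ equals a constant $-s$ on $\p S$. The value $s=0$ is allowed.

\begin{definition}
An imperfection $\rho\in\CH$ is \textbf{generic} if $T$ is Morse--Smale and the only membrane state is zero. The set of such $\rho$ is denoted by $\CG$.
\end{definition}

\begin{theorem}[Genericity]\label{th:generic}
The set $\CG$ is open and dense in $\CH$ in the $C^\infty$ topology.
\end{theorem}

\begin{theorem}[Scaling of the critical load]\label{th:main}
For every $\rho\in\CG$,
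\[
\hat\lambda(h)\asymp h^{16/9},\qquad K(V_h)\asymp h^{4/3},\qquad\ell(u^h)\asymp\|\sigma_h\|^2\asymp h^{-1}.
\]
\end{theorem}

The last estimate shows that $\sigma_h$ is unbounded as $h\to0$. Hence \cite[Theorem~2.6]{gh}, which relates $\hat\lambda(h)$ to the nonlinear problem, does not apply. We prove the nonlinear instability directly. Let $S'=\T\times(L/4,3L/4)$ and let $\CC_h'$ be the part of the shell over $S'$.

\begin{theorem}[Nonlinear instability]\label{th:nonlinear}
For every $\rho\in\CG$ there are $\delta,C_*>0$ such that the following holds for small $h$ and $\lambda=C_*h^{16/9}$. Suppose that a Lipschitz deformation $y$, with strain $\mathsf E=\frac12(\nabla y^T\nabla y-I)$, satisfies
\begin{equation}\label{close}
\|\nabla y-I\|_{L^\infty(\CC_h')}\le\delta,\qquad\|\mathsf E-\lambda e(u^h)\|_{L^2(\CC_h')}\le\delta\|\lambda e(u^h)\| .
\end{equation}
Then there is a Lipschitz variation $\phi$, vanishing outside $\CC_h'$, such that
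\[
\delta^2\mathcal E(\phi)=\int_{\CC_h}(W_{FF}(\nabla y)\nabla\phi,\nabla\phi)<0 .
\]
\end{theorem}

Thus, by the load $C_*h^{16/9}$, every branch of equilibria has ended, lost stability, or departed from the linear response. We remark that the proofs are unchanged if any smooth radial traction is added to $\ell$. In particular, the load may be taken tangent to the shell.

\section{Infinitesimal bendings of the middle surface}\label{s:surface}
We write $\lin(F,G,\dots)$ for a linear expression in $F,G,\dots$ whose coefficients are smooth and independent of $h$.

\subsection{Strains and stresses along asymptotic lines}
For $v:S\to\R^3$ let $\gamma_{\alpha\beta}=\frac12(\p_\alpha v\cdot x_\beta+\p_\beta v\cdot x_\alpha)$ and $\gamma_\pm=D_\pm v\cdot\tau_\pm$. The strain $\gamma$ is determined by $\gamma_+,\gamma_-,\gamma_{\theta\theta}$.

\begin{lemma}
There are smooth $\varpi>0$ and $\beta_\pm$ such that $p_\pm=v\cdot\tau_\pm/\varpi$ satisfy
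\begin{equation}\label{hyp}
D_\pm p_\pm-(\p_\theta c_\pm)p_\pm-\beta_\pm p_\mp=\gamma_\pm/\varpi .
\end{equation}
\end{lemma}
\begin{proof}
Write $D_\pm\tau_\pm=\alpha_\pm\tau_\pm+\beta_\pm\tau_\mp$. We have $[D_+,D_-]=\kappa(D_+-D_-)$ with $\kappa=\p_\theta c_+-D_+\log(c_+-c_-)$. Let $\Delta=\det(\tau_+,\tau_-,D_-\tau_+)\neq0$. Applying $D_+$ to its three columns gives $\alpha_+\Delta$, $-\kappa\Delta$ and $(\alpha_+-\kappa)\Delta$. Hence $\alpha_+=\p_\theta c_++D_+\log\varpi$, where $\varpi=|\Delta|^{1/2}/|c_+-c_-|$. By symmetry the same holds for $\alpha_-$, and (\ref{hyp}) follows.
\end{proof}

We call $v$ \emph{admissible} if $v\cdot e_\theta=0$, that is $p_+=p_-$, on $\p S$. Let $\ell_0$ be the functional $\ell$ with $e_z$ replaced by $x_z$. It depends only on $p=(p_+,p_-)$. If $v$ is admissible and $\gamma_{\theta\theta}=0$, then $v\cdot e_r=0$ on $\p S$, so that $\ell(v)=\ell_0(v)$. A membrane state satisfies
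\begin{equation}\label{work}
\int_S\sum_\pm n_\pm\gamma_\pm(v)=s\,\ell_0(v)\qquad\text{for smooth admissible }v .
\end{equation}

We shall meet several solutions of the equilibrium equations for vector forces $N^\alpha$ and moments $hM^\alpha$,
\begin{equation}\label{system}
\p_\alpha N^\alpha=0,\qquad x_\alpha\times N^\alpha+h\p_\alpha M^\alpha=0 .
\end{equation}
Write $N^\alpha=N^{\alpha\beta}x_\beta+Q^\alpha\nu$. The second equation and the normal component of the first give
\begin{equation}\label{comp}
\begin{gathered}
J_0Q^z=-hx_\theta\cdot\p_\alpha M^\alpha,\qquad (Q^\theta,\ N^{\theta z}-N^{z\theta})=\lin(h\p_\alpha M^\alpha),\\
b_{\alpha\beta}N^{\alpha\beta}=-\p_\alpha Q^\alpha .
\end{gathered}
\end{equation}
Define $N_\pm$ and $Z$ by
\begin{equation}\label{split}
N^z=\sum_\pm N_\pm\tau_\pm+Q^z\nu,\qquad N^\theta=\sum_\pm c_\pm N_\pm\tau_\pm+Z .
\end{equation}
Then $b_{\alpha\beta}N^{\alpha\beta}=b_{\theta\theta}(N^{\theta\theta}-\sum c_\pm^2N_\pm)+b_{\theta z}(N^{\theta z}-N^{z\theta})$, and therefore
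\begin{equation}\label{Z}
Z=\lin(h\p_\alpha M^\alpha,\ \p_\alpha Q^\alpha).
\end{equation}
For a displacement $v$ and a rotation field $\omega:S\to\R^3$, put $r_\alpha=\p_\alpha v-\omega\times x_\alpha$. Then
\begin{equation}\label{hat}
\hat N^z=h\p_\theta\omega,\quad\hat N^\theta=-h\p_z\omega,\quad\hat M^z=r_\theta,\quad\hat M^\theta=-r_z
\end{equation}
solve (\ref{system}). This is the classical static--geometric analogy \cite{gold}.

\subsection{Reduction to the circle}
Any $p$ is completed to a displacement $v$ by the condition $\gamma_{\theta\theta}=0$, that is $v\cdot x_{\theta\theta}=\p_\theta(v\cdot x_\theta)$. Let $v[g]$ be the completion of the solution of the homogeneous system (\ref{hyp}) with $p_\pm=g$ at $z=0$. It has zero strain. Riemann's representation of the solution is
\begin{equation}\label{riemann}
p_\pm=\frac{g(a_\pm)}{\p_\theta a_\pm}+\int_{a_+}^{a_-}K_\pm(\theta,z,a)g(a)\,da
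\end{equation}
with smooth kernels. In particular $\ell_0(v[g])=\langle f,g\rangle$ for a smooth function $f$ on $\T$. The failure of admissibility at $z=L$ is measured by
\begin{equation}\label{M}
\CM g=\big((p_+-p_-)\p_\theta a_+\big)\big|_{z=L}\circ a_+(\cdot,L)^{-1}=g-T_{-1}g+\CK g .
\end{equation}
Here $T_mg=(T')^m\,g\circ T$, and $\CK g(\theta)$ is the integral of $g$ against a smooth kernel from $\theta$ to $T(\theta)$. Both $\CK$ and $\CK^*$ gain one derivative.

To restore admissibility, let $p'$ solve the homogeneous system with $p'=(p_+-p_-,0)$ at $z=L$. Take a smooth $\chi(z)$ equal to $0$ for $z<L/3$ and to $1$ for $z>2L/3$. The completion $\tilde v[g]$ of $p-\chi p'$ is admissible, its strain is supported in $L/3\le z\le2L/3$, and
\begin{equation}\label{tilde}
\begin{gathered}
\|\gamma\|_{L^r}\ls\|\CM g\|_{L^r},\qquad\|\gamma\|_{H^1}+\|\tilde v[g]-v[g]\|\ls\|\CM g\|_1,\\
\|\tilde v[g]\|_{H^2}\ls\|g\|_3,\qquad|\ell(\tilde v[g])-\langle f,g\rangle|\ls\|\CM g\|_0 .
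\end{gathered}
\end{equation}

\begin{lemma}\label{l:states}
Membrane states correspond linearly and bijectively to smooth solutions $(\varphi,s)$ of $\CM^*\varphi=sf$.
\end{lemma}
\begin{proof}
Fix $s$. The solutions of (\ref{membrane}) with $n_++n_-=-s$ at $z=L$ are parametrized by $n_+(\cdot,L)$. At $z=L$ the vector $\sum n_\pm\tau_\pm+sx_z$ is an arbitrary multiple of $x_\theta$. Its work on $v[g]$ is thus $-\langle\varphi,\CM g\rangle$, and $\varphi$ is an equivalent parameter. Since $v[g]$ has no strain, Green's formula gives
\[
s\langle f,g\rangle-\langle\varphi,\CM g\rangle=\int_{z=0}(n_++n_-+s)\varpi g\,d\theta .\qedhere
\]
\end{proof}

\subsection{Singular bendings}
Suppose that $T$ is Morse--Smale. It has finitely many periodic orbits, and all other orbits run from a repelling one to an attracting one. Choose smooth $\chi_++\chi_-=1$, with $\chi_+=0$ near the repelling points and $\chi_-=0$ near the attracting ones. The support of $\chi_+$ splits into compact subsets of the basins of attraction. On each such set the chain rule gives
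\[
(T^j)'\asymp\Lambda^j,\qquad|\p^lT^j|\le C_l(T^j)'\qquad(j\ge0,\ l\ge1),
\]
where $\Lambda^q<1$ is the multiplier of the orbit. The constants are locally uniform in $\rho$. If $\chi$ and $G$ are supported in such a set, a change of variables gives, for $l\ge0$,
\begin{equation}\label{scale}
\|\chi T_m^jF\|_l\ls\Lambda^{j(m-1/2)}\|F\|_l,\qquad\|T_{-1}^{-j}G\|_{W^{l,r}}\ls\Lambda^{j(1+1/r-l)}\|G\|_{W^{l,r}} .
\end{equation}
The same holds for $T^{-1}$ on the support of $\chi_-$. All sums below are estimated separately on these pieces. Define
\begin{gather*}
\CR G=\sum_{j\ge0}T_{-1}^j(\chi_-G)-\sum_{j\ge1}T_{-1}^{-j}(\chi_+G),\qquad\Pi\eta=\sum_{j\in\mathbb Z}T_{-1}^j\eta,\\
\CL F=\chi_+\sum_{j\ge0}T_1^jF-\chi_-\sum_{j\ge1}T_1^{-j}F,
\end{gather*}
where $\eta$ always vanishes near the periodic points. By (\ref{scale}), $\CR$ is bounded on $L^2$ and $H^1$, and $\Pi\eta\in H^1$ if $\eta\in H^1$. Since $T_{-1}^*=T_2^{-1}$, both $\CR^*$ and $\CL$ are bounded on every $H^l$, $l\ge0$. The sums telescope:
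\[
(I-T_{-1})\CR=I,\qquad(I-T_{-1})\Pi=0,\qquad\CL(I-T_1)=I .
\]
So $\CM\CR=I+\CK\CR$ is Fredholm on $L^2$ and $H^1$. If $\varphi\in H^{-1}$ and $\CM^*\varphi=sf$, then $\varphi=\CR^*(sf-\CK^*\varphi)$. Hence $\varphi$ is smooth and, locally uniformly in $\rho$,
\begin{equation}\label{coker}
\|\varphi\|_l\le C_l(\|\varphi\|_0+|s|).
\end{equation}

\begin{lemma}\label{l:circle}
Let $\rho\in\CG$.
\begin{itemize}
\item[(a)] $\CM$ maps $H^1$ onto $H^1$.
\item[(b)] If $g\in H^2$ and $\int_{z=0}\varpi g\,d\theta=0$, then
\[
\|g\|_2\ls\|\CM g\|_2,\qquad\|g\|_1^2\ls\|\CM g\|_1\|\CM g\|_2 .
\]
\item[(c)] There are smooth $g_\eps$ such that, as $\eps\to0$,
\[
\langle f,g_\eps\rangle\to1,\quad\|\CM g_\eps\|_0\ls\eps^{3/2},\quad\|\CM g_\eps\|_{L^{4/3}}\ls\eps^{7/4},\quad\|g_\eps\|_3\ls\eps^{-3/2}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) The range contains that of $\CM\CR$, so it is closed. A functional annihilating it is smooth, and vanishes by Lemma~\ref{l:states}.

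(b) First let $g$ be smooth with $\CM g=0$. Then $v=v[g]$ is admissible and $\p_\alpha v=\omega\times x_\alpha$ for a smooth $\omega$. By (\ref{comp})--(\ref{hat}), $\hat N_\pm$ solve (\ref{membrane}). On $\p S$ the vector $v$ is parallel to $e_z$, so $\omega\cdot e_z=0$ and $\hat N_++\hat N_-=h\p_\theta\omega\cdot e_z=0$ there. This is a membrane state, so $\omega$ is constant. Thus $v$ is an axial translation, and the normalization gives $g=0$.

Differentiating (\ref{M}) twice gives $(\CM g)''=(I-T_1)g''+\mathcal Ng$, where $\mathcal N:H^{l+1}\to H^l$. Hence, with $G=\CM g$,
\[
\CF g:=g''+\CL\mathcal Ng=\CL G''.
\]
Every $H^1$ solution of $\CF g=0$ is smooth. By the previous paragraph and compactness,
\[
\|g\|_l\ls\|\CF g\|_{l-2}+\|G\|_0,\qquad l=1,2 .
\]
The case $l=2$ is the first inequality. For the second, note that $T_1^jG''=(G'\circ T^j)'$. Therefore
\[
\|\CL G''\|_{-1}\ls\sum_{j}\min\big(\Lambda^{-j/2}\|G\|_1,\ \Lambda^{j/2}\|G\|_2\big)\ls\|G\|_1^{1/2}\|G\|_2^{1/2}.
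\]

(c) Let $Y=\{\Pi\eta+\CR G:\eta\in C^\infty,\ G\in L^2\}$. It contains every smooth $g$, because
\[
g=\Pi\big((\chi_--\chi_-\circ T)T_{-1}g\big)+\CR(I-T_{-1})g .
\]
Suppose that $f$ annihilates $Y\cap\ker\CM$. Then $\CM g\mapsto\langle f,g\rangle$ is well defined on $\CM Y$. It is bounded on the closed subspace $\CM\CR L^2$ of finite codimension, hence bounded. This gives $\varphi\in L^2$ with $\CM^*\varphi=f$, contrary to $\rho\in\CG$.

So there is $g=\Pi\eta+\CR G\in Y$ with $\CM g=0$ and $\langle f,g\rangle=1$. From $G=-\CK g$ we get successively $G\in H^1$, $g\in H^1$ and $G\in H^2$. Let $g_\eps$ be the mollification of $g$ at scale $\eps$ with an even kernel. Apply (\ref{scale}) with $l=0,2$ to each term of the series for $g$. For $1<r\le2$,
\[
\|g-g_\eps\|_{L^r}+\eps^3\|g_\eps'''\|_{L^r}\ls\sum_j\Lambda^{j(1+1/r)}\min(1,\eps^2\Lambda^{-2j})\ls\eps^{1+1/r}.
\]
Since $\CM g_\eps=\CM(g_\eps-g)$, the claim follows.
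\end{proof}

\subsection{Proof of Theorem~\ref{th:generic}}
The Morse--Smale condition is open. By (\ref{coker}), normalized membrane states for $\rho_j\to\rho$ subconverge in $C^\infty$ to a nonzero state for $\rho$. Hence $\CG$ is open.

\emph{Morse--Smale maps are dense.} Vary $\rho$ by $\dot\rho=\eps\eta(\theta)\zeta(z/\eps)$, where $\zeta$ has compact support, $\zeta(0)=0$ and $\zeta'(0)=1$. The variations of $c_\pm$ are supported in $z\ls\eps$ and equal
\[
\dot c_\pm=\mp\frac{(e_r\cdot\nu)\,\eta\,\zeta''(z/\eps)}{\eps\, b_{\theta\theta}(c_+-c_-)}+O(1).
\]
So for any smooth $\psi$ we can choose $\eta$ such that the two families of lines are shifted by $\pm\psi+O(\eps)$ across this layer. Then $\dot T=T'\psi+\psi\circ T+O(\eps)$.

The choice $\psi=1$ gives a family with $\dot T>0$. Along it the rotation number is strictly increasing at irrational values \cite[\S11.1]{kh}, so we may assume that it is rational. Then $F=T^q-\mathrm{id}-2\pi p$ has a zero for some integers $p$ and $q\geq1$. If $F\not\equiv0$, a small move along the monotone family makes $F$ change sign. If $F\equiv0$, the same is achieved by a $\psi$ with opposite signs on two orbits. Finally, by Sard's theorem, almost every small move along a monotone family makes all zeros of $F$ simple.

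\emph{Membrane states can be removed.} In an open set of Morse--Smale imperfections choose $\rho$ whose space of states has the least dimension. This dimension is finite by (\ref{coker}). Suppose there is a nonzero state, and write its stress as $n^{\alpha\beta}x_\alpha\otimes x_\beta$. Let $\dot\rho\in C_c^\infty(S)$. By minimality and (\ref{coker}), $n$ is a $C^\infty$ limit of states $n_j$ for a subsequence of the imperfections $\rho+\dot\rho/j$.

Take any $g\in H^1$ with $\CM g=0$ and $\langle f,g\rangle=0$. In the identity (\ref{work}) for $n_j$ insert $\tilde v[g^i]$, built on the unperturbed surface from smooth $g^i\to g$ in $H^1$. Let $i\to\infty$, using (\ref{tilde}), and then $j\to\infty$. We obtain
\[
\int_S\p_\beta\big(n^{\alpha\beta}\p_\alpha(\dot\rho\,e_r)\big)\cdot v[g]=0 .
\]
Since $\dot\rho$ is arbitrary and $v[g]\in L^2$, the function $w=v[g]\cdot e_r$ satisfies
\[
n_+D_+^2w+n_-D_-^2w\in H^{-1}_{\rm loc}.
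\]
By (\ref{riemann}), $w=A_+g'(a_+)+A_-g'(a_-)$ modulo $H^1$, with smooth nonvanishing $A_\pm$. Suppose, for instance, that $n_-\ne0$ on a rectangle in the local coordinates $(a_+,a_-)$. There $g'''(a_+)+\lin(g'''(a_-))\in H^{-1}_{\rm loc}$. Integrating against a bump in $a_-$ shows that $g\in H^2(I)$ on an interval $I$ which does not depend on $g$.

Shrink $I$ so that it stays away from the periodic points and its iterates are disjoint. For all $\eta$ in a subspace of finite codimension in $H_0^1(I)$, we can solve $(I+\CK\CR)G=-\CK\Pi\eta$ so that $g=\Pi\eta+\CR G$ has $\langle f,g\rangle=0$. Then $\CM g=0$ and, as above, $G\in H^2$. On $I$ the sum $\CR G$ is finite and $\Pi\eta=\eta$. So all these $\eta$ lie in $H^2(I)$, which is impossible. Hence $\rho\in\CG$.\qed

\section{Trivial branch}\label{s:stress}
From now on $\rho\in\CG$ and
\[
k=h^{-1/3}.
\]
We denote by $[\omega]$ the matrix of $a\mapsto\omega\times a$.

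\subsection{Korn constant and compliance}
Let $F_h$ be the mollification of $\bar F$ at scale $h$, after even reflection at the ends, and set $\osc F=\|F-F_h\|+h\|\nabla F_h\|$. Korn's inequality on cells of size $h$ gives $\osc{\nabla\phi}\ls\|e(\phi)\|$; see \cite[\S5]{lm}. To $\phi$ we associate $v=\bar\phi$ and $\omega=\frac12(\mathrm{curl}\,\phi)_h$. Then $r_\alpha=\overline{(\nabla\phi-[\omega])X_\alpha}$, and
\begin{equation}\label{cell}
\|\nabla\phi-[\omega]\|+\|r\|+h\|\nabla\omega\|\ls\|e(\phi)\| .
\end{equation}
Conversely, any pair $(v,\omega)$ gives a field
\begin{equation}\label{ext}
\phi=v+t\,\omega\times\nu,\qquad\bar\phi=v,\qquad\nabla\phi-[\omega]=(r_\alpha+t\,\p_\alpha\omega\times\nu)\otimes X^\alpha .
\end{equation}
The \emph{Kirchhoff extension} of $v\in H^2$ is (\ref{ext}) with $\omega=\lin(\nabla v)$ determined by $r_\alpha=\gamma_{\alpha\beta}x^\beta$. It satisfies $\|e(\phi)\|\ls\|\gamma\|+h\|v\|_{H^2}$.

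\begin{lemma}\label{l:korn}
For $\phi\in V_h$,
\begin{equation}\label{korn}
\|\phi\|_{H^1}+\|\omega\|\ls k^2\|e(\phi)\|,\qquad\|\bar\phi\|_{L^2(\p S)}\ls k^{3/2}\|e(\phi)\| .
\end{equation}
Moreover, $K(V_h)\asymp k^{-4}$ and $\ell(u^h)\asymp\|\sigma_h\|^2\asymp k^3$.
\end{lemma}
\begin{proof}
Let $\|e(\phi)\|=1$. By (\ref{cell}) and Poincar\'e's inequality, $(v,\omega)$ is within $O(k^3)$ of a rigid motion in $H^1$. The conditions in $V_h$ exclude all rigid motions, so $\|v\|_{H^1}+\|\omega\|_{H^1}\ls k^3$.

Say that $F\in\mathcal Z^l$ if, locally in $S$, it is the sum of a term $O(k^3)$ in $H^l$ and a term $O(1)$ in $H^{l-3}$. The gradient and the plane symmetrized gradient have left parametrices of order $-1$. Since $\nabla v\in\mathcal Z^1$, we get $v\in\mathcal Z^2$. The symmetrized gradient of $(v\cdot x_\alpha)$ is $\gamma_{\alpha\beta}+v\cdot x_{\alpha\beta}\in\mathcal Z^2$, so $p\in\mathcal Z^3$.

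Hence, on some circle $z=z_0$, $p$ is the sum of a term $O(k^3)$ in $H^3(\T)$ and a term $O(1)$ in $L^2(\T)$. The right side of (\ref{hyp}) is $O(1)$ in $L^2$, so the same decomposition holds at $z=0$, where $p_+=p_-$. Let $g$ be the smooth term there, normalized as in Lemma~\ref{l:circle}(b) by a bounded correction. The tangential part of $v'=v-v[g]$ is $O(1)$ in $L^2(\T)$ for every $z$. Taking $z=L$,
\[
\|\CM g\|_0\ls1,\qquad\|g\|_3\ls k^3 .
\]
Interpolation and Lemma~\ref{l:circle}(b) give $\|g\|_1\ls k^{3/2}$ and $\|g\|_2\ls k^2$. So $v[g]$ and its rotation satisfy (\ref{korn}).

Let $\omega'$ be $\omega$ minus the rotation of $v[g]$. The identity $v'\cdot x_{\theta\theta}=\p_\theta(v'\cdot x_\theta)-\gamma_{\theta\theta}$ gives $\|v'\|_{H^{-1}}\ls1$, and then $\|\omega'\|_{H^{-2}}\ls1$. Interpolating with $\|\omega'\|_{H^1}\ls k^3$ we find $\|\omega'\|\ls k^2$. Thus $\|v'\|_{H^1}\ls k^2$, $\|v'\|\ls k$ and $\|v'\|_{L^2(\p S)}\ls k^{3/2}$. This proves (\ref{korn}).

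We have $\ell(u^h)=\sup\ell(\phi)^2/\mathfrak S_h(\phi)\ls k^3$. The Kirchhoff extension of $\tilde v[g_{1/k}]$ gives the opposite bound, by (\ref{tilde}) and Lemma~\ref{l:circle}(c).

Finally take $g=\cos(\lfloor k\rfloor\theta)$ and $v=\tilde v[g]$. Its Kirchhoff extension has $\|e(\phi)\|\ls1$, and $\|v\|\ls k$. On $z<L/3$ the strain vanishes, so there $\|v\|_{H^1}\gtrsim\|p\|_{H^2}\gtrsim\|g\|_2\asymp k^2$. Hence $K(V_h)\ls k^{-4}$.
\end{proof}

\subsection{Regularity of the stress}
In view of Section~\ref{s:instab} we treat two end loads at once.
\begin{itemize}
\item[(I)] The axial load $\ell$. We put $n^0_\pm=0$ and $\Theta=k^{3/2}$.
\item[(II)] The load $\ell^0(\phi)=\int_S\sum n^0_\pm\gamma_\pm(\bar\phi)$, where $n^0$ is a smooth solution of (\ref{membrane}). It is a smooth tangential traction on $\p S$. We put $\Theta=1$.
\end{itemize}
Let $u$ and $\sigma$ solve (\ref{linel}) for either load, so that $\|\sigma\|\ls\Theta$. Let $\CA$ be the class of $h$-dependent functions with
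\[
\|\p_\theta^jF\|\le C_jk^j\Theta\qquad\text{for all }j\ge0 .
\]

\begin{lemma}\label{l:reg}
Let $\omega$ be the rotation associated with $u$. Then $\sigma$, $\nabla u-[\omega]$ and $h\nabla\omega$ belong to $\CA$. Also,
\[
\|\p_z\sigma\|_{L^2(\CC_h')}\ls k\Theta,\qquad\|\sigma\|_\infty\ls k^3\Theta .
\]
\end{lemma}
\begin{proof}
Describe a displacement by $U=(u\cdot x_\theta,u\cdot x_z,u\cdot\nu)$. In the coordinates $(\theta,z,t)$ the strain is $\frac12(\p_iU_j+\p_jU_i)$ plus an operator of the form
\[
PU=\lin(U)+t\,\lin(\p U).
\]
Let $\CD$ be the Lie derivative along $\p_\theta$, or along $\chi(z)\p_z$ with $\chi\in C_c^\infty(0,L)$. It acts on $U$ as on a one-form and on the strain as on a covariant tensor. Both flows preserve $V_h$, so difference quotients show that $\CD^ju\in V_h$ for all $j$. Commuting, we get
\begin{equation}\label{commute}
\CD^je(U)-e(\CD^jU)=\sum_{l<j}P_l\CD^lU=\sum_{l<j}\CD^lP_l'U,
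\end{equation}
where $P_l,P_l'$ have the same form as $P$.

Fix $j\ge2$ and put $w=\CD^ju$. Let $\mu\ge k$ be the least number with $\|e(w)\|\le\mu^j\Theta$. Apply (\ref{korn}) to $u$ and $w$, and use the Landau--Kolmogorov interpolation inequality for the generator $\CD$. For $1\le l\le j$,
\[
\|\CD^lu\|_{H^1}\ls k^2\mu^l\Theta,\qquad\|u\|+\|\CD^lu\|\ls k^2\mu^{l-1}\Theta .
\]
So for $U=u$ the expression (\ref{commute}) has norm $\ls k\mu^{j-1}\Theta$. It follows that $\|\CD^le(u)\|\ls\mu^l\Theta$ for $l\le j$. Also $\|P_l'w\|\ls k\mu^j\Theta$.

Now test (\ref{linel}) with $\CD^jw$, use the last form of (\ref{commute}) for $U=w$, and integrate by parts. The load is smooth, so it contributes $\ls\|u\|_{H^1}$. We obtain
\[
\|e(w)\|^2\ls k\mu^{2j-1}\Theta^2+k^2\Theta .
\]
Hence $\mu\ls k$. This proves the claims about the derivatives of $\sigma$.

The seminorm $\osc\cdot$ is invariant under shifts in $\theta$, and $\osc{aF}\ls\osc F+h\|F\|$ for smooth $a$. With $\CD=\p_\theta$ and $j\geq2$ this gives
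\[
\osc{\p_\theta^j\,\mathrm{curl}\,u}\ls\sum_{l\le j}\|e(\CD^lu)\|\ls k^j\Theta .
\]
The case $j=1$ follows by interpolation. The $L^\infty$ bound is proved in Appendix~\ref{app}.
\end{proof}

\subsection{Structure of the stress}
Let $\CB=\CA+k^{-1}\p_z\CA$. Here functions are extended by zero and differentiated on $\T\times\R$, so elements of $\CB$ act on test functions that need not vanish on $\p S$. Note that $\p_\theta\CB\subset k\CB$ and $h\p_\alpha\CA\subset k^{-2}\CB$.

\begin{theorem}\label{th:structure}
There are functions $n_\pm$ such that
\begin{gather}
\overline{J\sigma}-\sum_\pm(n^0_\pm+n_\pm)\tau_\pm\otimes\tau_\pm\in k^{-1}\CB,\label{mean}\\
\|n_\pm\|_{L^2_zH^j_\theta}+\|D_\pm n_\pm\|_{L^2_zH^j_\theta}\le C_jk^j\Theta,\qquad j\ge-1 .\label{waves}
\end{gather}
\end{theorem}

The difficulty is the boundary layer of width $\sqrt h$ at the ends. It is controlled by the following one-dimensional estimate, in which $|\zeta|_h=\|\zeta\|+\sqrt h\|\zeta'\|$.

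\begin{lemma}\label{l:edge}
Let $a>0$ and $\alpha_1,\alpha_2$ be smooth on $[0,L]$, with $\alpha_1\alpha_2>0$. Suppose that $\mu\in H_0^1$ and $\hat\mu\in H^1$ satisfy
\begin{align*}
\Big|\int ha\mu'\zeta'+\alpha_1\hat\mu\zeta\Big|&\le F|\zeta|_h\quad(\zeta\in H^1),\\
\Big|\int ha\hat\mu'\zeta'-\alpha_2\mu\zeta\Big|&\le F|\zeta|_h\quad(\zeta\in H^1_0).
\end{align*}
Then $|\mu|_h+|\hat\mu|_h\ls F$.
\end{lemma}
\begin{proof}
Take $\zeta=\hat\mu$ in the first inequality, $\zeta=\mu$ in the second, and subtract. Then take $\zeta=\mu$ in the first. This gives $|\mu|_h^2+\|\hat\mu\|^2\ls F(|\mu|_h+|\hat\mu|_h)$. By the second inequality, $\sqrt h\,a\hat\mu'=\psi+F_1$ with $\|F_1\|\ls F$ and $\sqrt h\|\psi'\|\ls\|\mu\|+F$. Smooth averages of $\psi$ over intervals of length $\sqrt h$ are controlled by $\hat\mu$ and $F_1$, after integration by parts. Poincar\'e's inequality on these intervals gives $\|\psi\|\ls\|\mu\|+\|\hat\mu\|+F$, and the lemma follows.
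\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
Write $F\equiv G$ if $F-G\in k^{-2}\CB$.

\emph{Step 1: equilibrium and compatibility.} Define
\[
N^\alpha=\overline{J\sigma X^\alpha},\qquad M^\alpha=\nu\times(J\sigma X^\alpha)^{(1)} .
\]
Testing (\ref{linel}) with (\ref{ext}) gives (\ref{system}). No boundary condition is imposed on $\omega$, so $M^z=0$ on $\p S$ and the second equation holds on $\T\times\R$. None is imposed on $v\cdot\nu$ either. So the last equation in (\ref{comp}) holds on $\T\times\R$ up to the normal component of the load. This component vanishes in case (II). In case (I) it lies in $k^{-1}\CB$, because $\delta_{z=0}=\p_z(\chi(kz)1_{z>0})-k\chi'(kz)1_{z>0}$ for a cutoff $\chi$.

The test functions $ta$ and $(t^2/h-h/12)a$, with $a=a(\theta,z)$, give $\bar\sigma\nu\equiv\sigma^{(1)}\nu\equiv0$. In particular,
\begin{equation}\label{meanN}
J_0\bar\sigma\equiv\overline{J\sigma}\equiv N^\alpha\otimes x_\alpha .
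\end{equation}
Define $\hat N^\alpha,\hat M^\alpha$ by (\ref{hat}) from the pair associated with $u$. By Lemma~\ref{l:reg}, both solutions of (\ref{system}) lie in $\CA$. Hence $\p_zN^z,\p_z\hat N^z\in k\CA$. Put $m=M^z\cdot x_\theta$ and $\hat m=\hat M^z\cdot x_\theta$. From (\ref{comp}),
\begin{equation}\label{edge0}
\begin{gathered}
Q^z+hJ_0^{-1}\p_zm\in k^{-2}\CA,\\
h\p_z(J_0^{-1}\p_zm)-b_{\theta\theta}N^{\theta\theta}-\lin(N^z)\in k^{-1}\CB .
\end{gathered}
\end{equation}
The same holds with hats. Relations involving $\hat N^\alpha$ are asserted only in the open set $S$.

\emph{Step 2: transport.} Suppose that $\p_zm\in A\CA$ for some $A\in[k,k^2]$. Then $Q^z\in hA\CA$ and $Z\in Ak^{-2}\CB$, by (\ref{edge0}) and (\ref{Z}). Inserting (\ref{split}) into $\p_\alpha N^\alpha=0$ gives $D_\pm N_\pm=\lin(N_+,N_-)+\lin(Q^z,\p_\theta Z)$. Move the $z$-derivative in $\p_\theta Z$ to the left. We get $F_\pm\in Ak^{-2}\CA$ with
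\begin{equation}\label{transport}
D_\pm(N_\pm-F_\pm)-\lin(N_+,N_-)\in Ak^{-2}(\CA+\p_\theta\CA).
\end{equation}
Apply the inequality
\begin{equation}\label{trace}
\sup_z\|F\|_{L^2_\theta}^2\ls\|F\|^2+\|F\|\|D_\pm F\|
\end{equation}
to $N_\pm-F_\pm$, $F_\pm$, $Q^z$ and their $\theta$-derivatives, noting that $D_\pm F_\pm$ and $D_\pm Q^z$ lie in $k\CA$. This argument is equally valid with hats, and shows that $\p_z\hat m\in A\CA$ implies
\begin{equation}\label{B}
\sup_z\|\p_\theta^j\hat N^z\|_{L^2_\theta}\le C_jBk^j\Theta
\end{equation}
with $B=(A/k)^{1/2}$. Without any assumption, (\ref{trace}) gives (\ref{B}) with $B=k^{1/2}$.

\emph{Step 3: Hooke's law.} We have $\hat m\equiv(\SL^{-1}\bar\sigma)x_\theta\cdot x_\theta$. By (\ref{meanN}) and (\ref{comp}),
\[
\hat m\equiv\kappa_1N^{\theta\theta}+\lin(N^z),\qquad\kappa_1>0 .
\]
Poincar\'e's inequality in $t$ gives $u-\bar u-t\,\omega\times\nu\in h\CA$. Therefore the components $e^{(1)}_{\alpha\beta}=e(u)^{(1)}x_\alpha\cdot x_\beta$ satisfy $12e^{(1)}_{\alpha\beta}\equiv h\,\sym\big((\p_\alpha\omega\times\nu)\cdot x_\beta\big)$. That is,
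\[
12e^{(1)}_{zz}\equiv J_0\hat N^{\theta\theta},\qquad(e^{(1)}_{\theta\theta},e^{(1)}_{\theta z})\equiv\lin(\hat N^z).
\]
Also $m\equiv-J_0^2\sigma^{(1)}x^z\cdot x^z$. Since $\sigma^{(1)}\nu\equiv0$, the positive definite plane stress law gives
\[
m\equiv-\kappa_2\hat N^{\theta\theta}+\lin(\hat N^z),\qquad\kappa_2>0 .
\]
Put $\alpha_i=b_{\theta\theta}/\kappa_i$. Then (\ref{edge0}) becomes
\begin{equation}\label{edge}
\begin{aligned}
h\p_z(J_0^{-1}\p_zm)-\alpha_1(\hat m-\hat m_0)&\in k^{-1}\CB&&\text{on }\T\times\R,\\
h\p_z(J_0^{-1}\p_z\hat m)+\alpha_2(m-m_0)&\in k^{-1}\CB&&\text{in }S,
\end{aligned}
\end{equation}
with $\hat m_0=\lin(N^z)$, $m_0=\lin(\hat N^z)$, and $m=0$ on $\p S$.

\emph{Step 4: the boundary layer.} Assume (\ref{B}), and let $A=k+k^{3/4}B$. Subtract from $m_0$ its boundary values times cutoffs of width $\sqrt h$. The result $m_1$ vanishes on $\p S$, and
\[
\p_zm_1\in A\CA,\qquad m_0-m_1\in\sqrt h\,A\CA .
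\]
For each $\theta$, apply Lemma~\ref{l:edge} to $\mu=m-m_1$ and $\hat\mu=\hat m-\hat m_0$. By (\ref{edge}) we may take $\|F\|_{L^2_\theta}\ls\sqrt h\,A\Theta$, since $k^{-1}+k^{-2}h^{-1/2}\ls k\sqrt h$. Apply it inductively to the $\theta$-derivatives as well. We conclude that $\p_zm,\p_z\hat m\in A\CA$.

Starting from $B=k^{1/2}$ we get $A\asymp k^{5/4}$. Step 2 then gives $B=k^{1/8}$, and hence $A\asymp k$.

Now use Step 2 with $A=k$, and set $n_\pm=N_\pm-F_\pm-n^0_\pm$. Then (\ref{mean}) follows from (\ref{meanN}) and (\ref{split}). The functions $n^0_\pm$ solve the homogeneous form of (\ref{transport}). So (\ref{waves}) holds for $j\ge0$, and for $j=-1$ it suffices to prove
\begin{equation}\label{low}
\|N_\pm-n^0_\pm\|_{L^2_zH^{-1}_\theta}\ls k^{-1}\Theta .
\end{equation}

\emph{Step 5: low frequencies.} Let $v$ be smooth, tangential and admissible. Testing (\ref{linel}) with $v$ and using (\ref{split}) gives
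\[
\Big|\int_S\sum_\pm(N_\pm-n_\pm^0)\gamma_\pm\Big|\ls k^{-1}\Theta\|v\|_{H^1}+\Big|\int_SZ\cdot\p_\theta v\Big| .
\]
The last term is also $\ls k^{-1}\Theta\|v\|_{H^1}$. Indeed $Z\in k^{-1}\CB$, and in the term containing $\p_z\p_\theta v$ we integrate by parts in $\theta$. By (\ref{hyp}) and Lemma~\ref{l:circle}(a), any $\gamma_\pm\in L^2_zH^1_\theta$ come from an admissible tangential $v$ with $\|v\|_{H^1}\ls\sum\|\gamma_\pm\|_{L^2_zH^1_\theta}$. This proves (\ref{low}).
\end{proof}

\subsection{Concentration of the stress}
In the coordinates $(a,z)$, with $a=a_\pm$, the estimate (\ref{waves}) says that $\|n_\pm\|_{H^1_zH^j_a}\ls k^j\Theta$. By Sobolev's inequality,
\begin{equation}\label{point}
\begin{gathered}
|n_\pm|+k^{-1}|\p_an_\pm|\ls k^{1/2}\Theta,\\
|n_\pm(a,z)-n_\pm(a,z')|\ls k^{1/2}\Theta|z-z'|^{1/2}.
\end{gathered}
\end{equation}
For the axial load $k^{1/2}\Theta=k^2$, and a compression of this size does occur.

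\begin{lemma}\label{l:band}
In case (I) there is $c>0$ such that, for each small $h$ and for one of the two signs, $n_\pm\le-ck^2$ on a band $\{|a_\pm-a_0|<c/k,\ |z-z_0|<c\}\subset S'$.
\end{lemma}
\begin{proof}
Test (\ref{linel}) with the Kirchhoff extension of $\tilde v[g_\eps]$, where $\eps=C_1/k$. By (\ref{ext}), (\ref{mean}), (\ref{tilde}) and Lemma~\ref{l:circle}(c),
\[
1+o(1)=\int_S\sum_\pm n_\pm\gamma_\pm+O(h\Theta\eps^{-3/2})+O\big(k^{-1}\Theta(\eps^{3/2}+k^{-1}\eps^{1/2})\big).
\]
The first error is $O(C_1^{-3/2})$ and the second tends to zero. Fix $C_1$ so that the integral is at least $1/2$. Since $\|\gamma\|_{L^{4/3}}\ls k^{-7/4}$, one of the functions, say $n_+$, has $L^4$ norm $\gtrsim k^{7/4}$ on $L/3\le z\le2L/3$. Its $L^2$ norm is $\ls k^{3/2}$. So $|n_+|\gtrsim k^2$ at some point $(a_1,z_0)$ of this region.

If this value is positive, integrate $n_+(\cdot,z_0)$ against a bump of height one and width $C_2/k$ centered at $a_1$. By (\ref{waves}) with $j=-1$, the integral is $\ls kC_2^{-1/2}$. By (\ref{point}), the positive part of $n_+$ contributes $\gtrsim k$. For large fixed $C_2$ it follows that $-n_+(a_0,z_0)\gtrsim k^2$ for some $a_0$. Now (\ref{point}) gives the band.
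\end{proof}

\section{Scaling of the critical load}\label{s:load}
\subsection{Lower bound}
Let $\|F\|_\pm^2=\int\sup_z|F|^2\,da_\pm$, the supremum being taken along the $D_\pm$-lines. This quantity is bounded by the right side of (\ref{trace}). Since the two families of lines are transversal,
\begin{equation}\label{bilinear}
\|FG\|\ls\|F\|_+\|G\|_- .
\end{equation}

\begin{lemma}\label{l:rot}
Let $\phi\in V_h$, $\|e(\phi)\|=1$, and $\Xi=\omega\times\tau_+$. For $\mu\ge k$ there are $\Xi_\mu$ with
\[
\|\Xi-\Xi_\mu\|\ls k^3/\mu,\qquad\|D_-\Xi_\mu\|\ls\mu^2,\qquad\|\Xi_\mu\|_-^2\ls k^3\mu .
\]
The same holds with the signs exchanged. Moreover,
\[
\|\omega\|_{L^4_zL^2_\theta}\ls k^2,\qquad\|\omega\|_{L^\infty_zL^2_\theta}\ls k^{9/4}.
\]
\end{lemma}
\begin{proof}
We know that $\|\Xi\|\ls k^2$ and $\|\nabla\Xi\|\ls k^3$. Apply (\ref{split}) to (\ref{hat}):
\[
hD_-\omega=c_-\hat N^z-\hat N^\theta=(c_--c_+)\hat N_+\tau_++c_-\hat Q^z\nu-\hat Z .
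\]
By (\ref{comp}), (\ref{Z}) and $\|r\|\ls1$, the last two terms are $O(h)$ in $H^{-2}(S)$. Hence $D_-\Xi-\lin(\omega)$ is bounded in $H^{-2}(S)$.

Let $\Xi_\mu$ be a mollification at scale $1/\mu$. Near each end we use a kernel supported on the inner side, and we glue by a fixed partition of unity. The first two bounds follow, with Friedrichs' commutator lemma. They give $\|\Xi_k\|_-^2\ls k^4$ and $\|\Xi_{2\mu}-\Xi_\mu\|_-^2\ls k^3\mu$. Summation over dyadic $\mu$ gives the third bound.

By interpolation, $\|\Xi_{2\mu}-\Xi_\mu\|_{L^4_zL^2_\theta}^2\ls k^{9/2}\mu^{-1/2}$, and summation gives the $L^4_zL^2_\theta$ bound. For the last bound take $\mu=k^{3/2}$ and apply (\ref{trace}) to $\Xi-\Xi_\mu$. Finally, $\omega=\lin(\omega\times\tau_+,\omega\times\tau_-)$.
\end{proof}

\begin{lemma}\label{l:tri}
For either load and all $\phi\in V_h$,
\[
\Big|\mathfrak C_h(\phi)-\int_S\sum_\pm n^0_\pm|\omega\times\tau_\pm|^2\Big|\ls k^{23/6}\Theta\|e(\phi)\|^2 .
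\]
\end{lemma}
\begin{proof}
Let $\|e(\phi)\|=1$. Every $F\in\CA$ satisfies $\|\sup_\theta|F|\|\ls k^{1/2}\Theta$. By (\ref{cell}), replacing $\nabla\phi$ by $[\omega]$ changes $\mathfrak C_h(\phi)$ by
\[
\ls\|\sigma\|_\infty+k^{1/2}\Theta\|\omega\|_{L^\infty_zL^2_\theta}\ls k^3\Theta .
\]
An element of $k^{-1}\CB$, applied to a quadratic expression in $\omega$, gives
\[
\ls k^{-1/2}\Theta\big(\|\omega\|^2_{L^4_zL^2_\theta}+k^{-1}\|\omega\|_{L^\infty_zL^2_\theta}\|\p_z\omega\|\big)\ls k^{15/4}\Theta .
\]
Both bounds are smaller than $k^{23/6}\Theta$. By (\ref{mean}) and symmetry it remains to estimate $\int n_+|\Xi|^2$.

Take $\mu=k^{4/3}$ in Lemma~\ref{l:rot}, so that
\[
\|\Xi-\Xi_\mu\|\ls k^{5/3},\qquad\|D_-\Xi_\mu\|\ls k^{8/3},\qquad\|\Xi_\mu\|_-\ls k^{13/6}.
\]
By (\ref{waves}), (\ref{point}) and (\ref{bilinear}),
\[
\Big|\int n_+(|\Xi|^2-|\Xi_\mu|^2)\Big|\ls\|n_+\|_\infty k^{10/3}+\|n_+\|_+k^{13/6}k^{5/3}\ls k^{23/6}\Theta .
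\]
In the coordinates $(a,z)$, $a=a_+$, let $\psi=(1+\p_a)^{-1}n_+$. By (\ref{waves}), including the case $j=-1$, we have $\psi,D_+\psi\in k^{-1}\CA$. Thus $\|\psi\|_+\ls k^{-1}\Theta$ and $\|\psi\|_\infty\ls k^{-1/2}\Theta$. Since $\p_a=\kappa(D_--D_+)$ for a smooth $\kappa$, we get $n_+-\kappa D_-\psi\in k^{-1}\CA$. This difference contributes $\ls k^{-1/2}\Theta\|\Xi_\mu\|_-^2\ls k^{23/6}\Theta$. Integration by parts, with the boundary terms, gives
\[
\Big|\int\kappa D_-\psi\,|\Xi_\mu|^2\Big|\ls\|\psi\|_\infty\|\Xi_\mu\|_-^2+\|\psi\|_+\|\Xi_\mu\|_-\|D_-\Xi_\mu\|\ls k^{23/6}\Theta .\qedhere
\]
\end{proof}

For the axial load $k^{23/6}\Theta=k^{16/3}$. Hence $\hat\lambda(h)\gtrsim h^{16/9}$.

\subsection{Upper bound}
We now complete the proof of Theorem~\ref{th:main} and prove Theorem~\ref{th:nonlinear}. The test function is a wave packet of the kind used in \cite{ts,har}, placed in the band of Lemma~\ref{l:band}. In the nonlinear problem its crests must follow the asymptotic lines of the \emph{deformed} shell. So we first estimate the deformed curvature.

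\begin{lemma}\label{l:frame}
Let $y$ satisfy (\ref{close}) with small $\delta\geq h$, and let $F=\nabla y$. There is a Lipschitz map $R:S'\to SO(3)$ such that, over $S'$,
\begin{gather*}
|R-I|\ls\delta,\qquad\|F-R\|+h\|\nabla R\|\ls\lambda\Theta,\\
\|h(\tilde b-b)+12\lambda e^{(1)}\|\ls\delta\lambda\Theta .
\end{gather*}
Here $\tilde b_{\alpha\beta}=-\sym(\p_\alpha(R\nu)\cdot Rx_\beta)$ and $e^{(1)}_{\alpha\beta}=e(u^h)^{(1)}x_\alpha\cdot x_\beta$.
\end{lemma}
\begin{proof}
The rigidity estimate of \cite{fjm} on cells of size $h$ gives $\osc F\ls\|\mathsf E\|\ls\lambda\Theta$. So the projection $R_0$ of $F_h$ onto $SO(3)$ has the first two properties. The director $\mathsf d=12h^{-1}y^{(1)}$ is a weighted mean of $F\nu$ over $t$. For any $R$ independent of $t$,
\begin{equation}\label{director}
\p_\alpha\mathsf d=R\,\p_\alpha\nu+12h^{-1}\big((F-R)X_\alpha\big)^{(1)} .
\end{equation}
Hence $|\mathsf d-\nu|\le\delta$ and $\|\mathsf d-R_0\nu\|+h\|\nabla(\mathsf d-R_0\nu)\|\ls\lambda\Theta$. Compose $R_0$ with the smallest rotation taking $R_0\nu$ to $\mathsf d/|\mathsf d|$. The resulting $R$ still has the first two properties, and
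\[
\p_\alpha(R\nu)\cdot Rx_\beta=|\mathsf d|^{-1}\p_\alpha\mathsf d\cdot Rx_\beta .
\]
The third property follows from (\ref{director}), (\ref{close}) and the identity $\sym R^T(F-R)=\mathsf E-\frac12(F-R)^T(F-R)$.
\end{proof}

Let $\eps,\delta$ be small constants and $C_3$ a large one. The implicit constants below do not depend on them, and $o(1)$ refers to $h\to0$ with all three fixed. Set
\begin{gather*}
d=\eps/k,\qquad q=(hd)^{-1/3},\qquad\zeta=hq^2=\frac1{qd}=\eps^{-2/3}k^{-1/3},\\
\eta=C_3\zeta,\qquad\lambda=h\eta k^{-2}=C_3\eps^{-2/3}h^{16/9}.
\end{gather*}
Write $W(F)=\widehat W(\mathsf E)$ and $\mathsf S=\widehat W'(\mathsf E)$. By (\ref{close}), on $\CC_h'$ we have $|\mathsf S|\ls\delta$, $\|\mathsf S-\lambda\sigma_h\|\ls\delta\lambda\Theta$, and
\begin{equation}\label{second}
(W_{FF}(F)\nabla\phi,\nabla\phi)\le C|\sym F^T\nabla\phi|^2+(\mathsf S,\nabla\phi^T\nabla\phi).
\end{equation}

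Suppose that the sign in Lemma~\ref{l:band} is $+$. The band contains disjoint coordinate squares of side $d$ and total area $\gtrsim1/k$. Given finitely many $L^2$ functions, we can therefore choose a square $\CQ$ on which each root mean square $|\cdot|_\CQ$ is $\ls k^{1/2}$ times the $L^2$ norm. By Lemmas~\ref{l:reg} and~\ref{l:frame} we may arrange that
\begin{gather*}
|\sigma_h|_\CQ+k^{-1}|\nabla e^{(1)}|_\CQ\ls k^2,\qquad|F-R|_\CQ+h|\nabla R|_\CQ\ls h\eta,\\
|\mathsf S-\lambda\sigma_h|_\CQ+|h(\tilde b-b)+12\lambda e^{(1)}|_\CQ\ls\delta h\eta .
\end{gather*}
Let $b^*$ be the mean of $b-12\lambda e^{(1)}/h$ over $\CQ$. By Poincar\'e's inequality,
\[
|\tilde b-b^*|_\CQ\ls(\eps+\delta)\eta,\qquad|b^*-b|\ls\eta\ \text{ on }\CQ .
\]
So $b^*$ is indefinite, and $b^*=\sym(\xi\otimes\xi')$ for bounded constant covectors with $\xi=(1,-c_-)+o(1)$.

Let $\chi$ be a fixed bump rescaled to $\CQ$. Define
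\begin{equation}\label{ansatz}
w=\chi e^{iq(\xi_\theta\theta+\xi_zz)},\qquad\phi=R\Big(w\nu+\Big(\frac{\xi'_\alpha w}{iq}-t\,\p_\alpha w\Big)x^\alpha\Big).
\end{equation}
Since $R\nu$ is a unit vector, differentiation gives
\begin{multline*}
R^T\nabla\phi=\p_\alpha w\,(\nu\otimes x^\alpha-x^\alpha\otimes\nu)\\
+w\big(\xi_\alpha\xi'_\beta+\p_\alpha(R\nu)\cdot Rx_\beta\big)x^\beta\otimes x^\alpha+O(\zeta+|\nabla R|/q).
\end{multline*}
The first term is antisymmetric. The symmetric part of the second has components $w(b^*-\tilde b)$. Also $|F-R||\nabla\phi|\ls q|F-R|+\delta|\nabla R|$, and $qh\to0$. Hence
\begin{equation}\label{cost}
|\sym F^T\nabla\phi|_\CQ\ls\zeta+(\eps+\delta+o(1))\eta .
\end{equation}
Let $\phi_1,\phi_2$ be the real and imaginary parts of $\phi$, and let $\xi^0=x^\theta-c_-x^z$. Then
\begin{gather*}
\sum_{i}\nabla\phi_i^T\nabla\phi_i=q^2G+o(q^2)+O(q|\nabla R|+|\nabla R|^2),\\
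G=\chi^2(\xi^0\otimes\xi^0+|\xi^0|^2\nu\otimes\nu).
\end{gather*}
We have $\xi^0\cdot\tau_-=0$ and $\xi^0\cdot\tau_+=c_+-c_-$. By (\ref{mean}) and Lemma~\ref{l:band},
\begin{equation}\label{gain}
d^{-2}\int_\CQ(\overline{J\sigma_h},G)\le-ck^2+Ck\eps^{-1}d^{-1/2}=-(c-o(1))k^2 .
\end{equation}
Since $\lambda k^2q^2=\eta\zeta$, the estimates (\ref{second}), (\ref{cost}) and (\ref{gain}) give
\[
d^{-2}\sum_i\delta^2\mathcal E(\phi_i)\le C\zeta^2+C(\eps+\delta+o(1))\eta^2-(c-C\delta-o(1))\eta\zeta .
\]
Choose first $C_3$ large, and then $\eps$ and $\delta$ small. The right side is then negative for small $h$. This proves Theorem~\ref{th:nonlinear}, with $C_*=C_3\eps^{-2/3}$.

Now repeat the computation with $F=R=I$, $\tilde b=b$, and $b^*$ the mean of $b$ over $\CQ$. It gives $\sum\mathfrak S_h(\phi_i)\ls d^2\zeta^2$ and $\sum\mathfrak C_h(\phi_i)\le-cd^2k^2q^2$. Therefore $\hat\lambda(h)\ls h\zeta k^{-2}\asymp h^{16/9}$. Together with Lemmas~\ref{l:korn} and~\ref{l:tri}, this proves Theorem~\ref{th:main}.\qed

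\subsection{Scaling instability}\label{s:instab}
We turn to the conjecture of \cite[\S2.2]{gh}. If $\rho_0\in\CH$ is axisymmetric, then $c_\pm^2=\rho_0''/(1+\rho_0)$, and $n_\pm=-1/2$ solves (\ref{membrane}). Take $\rho\in\CG$ close to $\rho_0$. Let $n^0$ solve (\ref{membrane}) with $n^0_\pm=-1/2$ at $z=0$. By continuity $n^0_\pm<0$ on $\overline S$. The load $\ell^0$ of case (II) is then a compression whose axial component is uniform at $z=0$ and nearly uniform at $z=L$.

\begin{theorem}\label{th:instab}
For this shell and the load $\ell^0+\eps\ell$,
\[
\hat\lambda(h)\asymp\frac{h^{16/9}}{\eps+h^{4/9}},
\]
uniformly in $\eps\in[0,1]$. In particular, $\hat\lambda(h)\asymp K(V_h)$ for $\eps=0$, while $\hat\lambda(h)/K(V_h)\to0$ for every $\eps>0$.
\end{theorem}
\begin{proof}
The functional $\mathfrak C_h$ is linear in the load. By Lemma~\ref{l:tri}, the one belonging to $\ell^0$ satisfies
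\[
-\mathfrak C^0_h(\phi)=\int_S\sum_\pm|n^0_\pm||\omega\times\tau_\pm|^2+o(k^4)\|e(\phi)\|^2 .
\]
By (\ref{cell}) and Lemma~\ref{l:korn}, the quotient $-\mathfrak C_h^0/\mathfrak S_h$ has supremum $\asymp k^4$ and infimum $\ge-o(k^4)$. For the load $\ell$, the quotient is $O(k^{16/3})$ and has supremum $\asymp k^{16/3}$. Thus $1/\hat\lambda(h)\ls k^4+\eps k^{16/3}$, and
\[
1/\hat\lambda(h)\ge\max\big(ck^4-C\eps k^{16/3},\ c\eps k^{16/3}-o(k^4)\big)\gtrsim k^4+\eps k^{16/3}.\qedhere
\]
\end{proof}

So the conjecture is false. The safe load inequality $\hat\lambda(h)\gtrsim K(V_h)/\|\sigma_h\|_\infty$ of \cite{gh} remains valid, but (\ref{gain}) shows that $\|\sigma_h\|_\infty\gtrsim h^{-2/3}$ under the axial load. The imperfections considered here weaken the shell by concentrating the stress in the trivial branch.

Finally, we note that the imperfection is fixed as $h\to0$, and that our constants depend on it. The theorems do not say at which thickness the exponent $16/9$ would become visible in an experiment.

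\appendix
\section{Pointwise bound on the stress}\label{app}
We prove that $\|\sigma\|_\infty\ls k^3\Theta$. Testing (\ref{linel}) with $\phi-\bar\phi$ shows that $u$ solves a pure traction problem. The traction is $\pm N^z/|X_\theta|$ on the end faces and zero elsewhere. Since $N^z\in\CA$ and $\p_zN^z=-\p_\theta N^\theta\in k\CA$, we have $|\p_\theta^jN^z|\ls k^{j+1}\Theta$.

Cover the shell by cells of size $h$, dilate each to unit size, and subtract a rigid motion. The dilated tractions are $O(k\Theta)$ with all their derivatives. By Korn's inequality, the dilated displacement is $O(h^{-1}\Theta)$ in $H^1$. It suffices to bound its strain pointwise by these quantities. Away from the edges this is standard elliptic regularity.

Along an edge, the faces meet at a right angle. Difference quotients bound all derivatives of $u$ along the edge in $H^1$. On each section normal to the edge, $u$ and these derivatives solve plane elliptic problems with smooth coefficients. Frozen at the corner, the principal part consists of the plane Lam\'e traction problem and the Neumann problem for the Laplacian. Their singular exponents solve
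\[
\sin(\mu\pi/2)=\pm\mu\qquad\text{and}\qquad\sin(\mu\pi/2)=0 .
\]
Taking real parts shows that the only root with $0<\mathrm{Re}\,\mu\le1$ is $\mu=1$. It is simple, and its eigenfunction is the rotation $y^\perp$.

The theory of corner singularities \cite{kon,gris} therefore gives the following, with estimates. Consider an $H^1$ solution of the frozen problem, with body force in $L^p$ and tractions in $W^{1-1/p,p}$ on each side. If $1<p<2$, it is in $W^{2,p}$ near the corner. If $p$ is slightly larger than $2$, it is a $W^{2,p}$ function plus a multiple of
\[
y^\perp\log|y|+|y|\Phi(y/|y|),\qquad\Phi\text{ smooth}.
\]
This singular term has bounded strain, because the logarithm multiplies a rotation.

The statement for $p<2$ extends to our coefficients by perturbation in a small neighborhood of the corner. So $\nabla u$ and its derivatives along the edge lie in every $L^p$, $p<\infty$, on each section. Elliptic estimates on dyadic annuli then give $|y|\nabla^2u\in L^p$. Hence the errors made by freezing the coefficients are admissible data for $p>2$. The second statement now shows that the strain is bounded.

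\end{document}
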